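\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}

\newcommand{\R}{\mathbf R}
\newcommand{\U}{\mathbf U}
\newcommand{\B}{\mathbf B}
\newcommand{\Cyl}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\Var}{\mathbf V}
\newcommand{\Gr}{\mathbf G}
\newcommand{\HM}{\mathscr H}
\newcommand{\LM}{\mathscr L}
\newcommand{\dens}{\boldsymbol\Theta}
\newcommand{\vol}{\boldsymbol\alpha}
\newcommand{\ud}{\,\mathrm d}
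\newcommand{\D}{\mathrm D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ap}{ap}

\begin{document}

\title{Optimal decay of the tilt and second order rectifiability of varifolds
without integrality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an $m$ dimensional varifold, $m\ge2$, of locally bounded first
variation whose density is bounded from below. Its tangent plane map is shown
to be differentiable almost everywhere in the weak Lebesgue space with exponent
$m/(m-1)$. No smaller Lorentz space with that exponent will do. For $m=2$ this
answers a question of Kolasi\'nski and Menne, and it implies their decay rate
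for the quadratic tilt-excess without the hypothesis of integrality. More
generally, the power decay rates of the tilt-excess which hold almost
everywhere are determined for all finite exponents and all Lebesgue conditions
on the mean curvature.

It is also proven that every rectifiable varifold of locally bounded first
variation is rectifiable of class $2$, with no condition on its density. The
tools are an estimate for pairs of points and optimal transport.
\end{abstract}

\paragraph{Keywords.} Varifold, first variation, tilt-excess, Lorentz space,
second order rectifiability, second fundamental form, optimal transport.

\section*{Introduction}

\subsection*{Overview}

For a varifold, the first variation takes the place of the Laplacian of a
function, and the tangent plane map takes the place of the gradient. This paper
studies how fast the tangent plane map settles down near a typical point.
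Kolasi\'nski and Menne \cite{KM} found the exact rate for the quadratic
tilt-excess of two dimensional integral varifolds of locally bounded first
variation. That rate contains a logarithm. They asked whether it stems from a
bound in weak $L^2$ without logarithm, and whether integrality is needed.

Both questions are answered here. Firstly, the weak type bound holds, in all
dimensions $m\ge2$ and in the stronger form of differentiability, see
Theorems~A and~B. Secondly, a lower bound on the density suffices. This rests
on Theorem~C, which extends Menne's second order rectifiability theorem to all
rectifiable varifolds of locally bounded first variation. Thirdly, the
resulting rates are optimal and the lower density bound cannot be dropped from
Theorem~A, see Theorem~D and Section~\ref{sec:examples}.

\subsection*{Known results}

The notation is explained in Section~\ref{sec:notation}.

\begin{citing}[General hypotheses]
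Suppose $2\le m<n$ are integers, $1\le p\le\infty$, $U\subset\R^n$ is open,
$V\in\Var_m(U)$, $\|\delta V\|$ is a Radon measure, and
$\dens^m(\|V\|,z)\ge1$ for $\|V\|$ almost all $z$. If $p>1$, suppose also that
$\|\delta V\|$ is absolutely continuous with respect to $\|V\|$ and that
$\mathbf h(V,\cdot)\in L^p_{\mathrm{loc}}(\|V\|)$. Let $\tau(z)$ be the
orthogonal projection onto the approximate tangent plane at $z$, and put
\[
 p^*=\frac{mp}{m-p}\ \text{ if $p<m$},\qquad p^*=\infty\ \text{ if $p\ge m$},
 \qquad q=\min\{2,p^*\}.
\]
\end{citing}

Thus $q=m/(m-1)$ if $p=1$. Integrality is not part of these hypotheses.

For \emph{integral} varifolds, the decay of the quadratic tilt-excess was
studied by Brakke \cite[5.7]{Bra} and Sch\"atzle \cite{Sch04,Sch09}. Menne
proved that these varifolds are rectifiable of class $2$ and, using
\cite{Men12}, found the best power rates for $(m,p)\ne(2,1)$, see
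\cite[4.8, 5.2]{Men13}; for the height-excess see also \cite[18.10]{Men23}. For
$(m,p)=(2,1)$, Theorem~A of \cite{KM} asserts
\begin{equation}\label{eq:KM}
 \int_{\B(c,r)}\|\tau-\tau(c)\|^2\ud\|V\|=o\bigl(r^4\log(1/r)\bigr)
 \quad\text{for $\|V\|$ almost all $c$},
\end{equation}
and Theorem~B there shows that this is sharp. The following problems are left
open in \cite{KM}.
\begin{itemize}
\item Question~4: for $(m,p)=(2,1)$, is
 $\sup_{t>0}t^2\|V\|(\B(c,r)\cap\{\|\tau-\tau(c)\|>t\})$ of order $O(r^4)$
 almost everywhere?
\item Remark~9.4: does \eqref{eq:KM} hold under the general hypotheses?
\item Question~3, on the power rates of $\int\|\tau-\tau(c)\|^\iota\ud\|V\|$:
 the endpoint for $(m,p)=(2,1)$ and $\iota>2$ remains open, and $\iota<2$ is
 not treated.
\item Question~2: for $p=\infty$, is some positive power of the approximate
 second fundamental form summable near almost all points? Powers above $1$ are
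 excluded there.
\end{itemize}

Without integrality, Santilli \cite{San21} proved rectifiability of class $2$
for $p=\infty$ under a lower density bound. The closest recent work is
\cite{San26}. There, for $p=1$ and \emph{assuming} rectifiability of class $2$,
he obtains the $L^1$ analogue of Theorem~A below on the way to Brendle's
isoperimetric inequality for varifolds. The related papers of Tsiamis
\cite{Tsi} and Gaudet \cite{Gau} also take rectifiability of class $2$ as an
input. Much more regularity is available for stationary integral varifolds, see
\cite{BDF} and the preprint \cite{OAI}, but by \cite[Theorem~C]{KM} almost
everywhere regularity fails already for bounded mean curvature.

\subsection*{Results of the present article}

For a set $E$ and a $\|V\|$ measurable function $f$, let
\[
 [f]_E=\sup_{t>0}\,t\,\|V\|(E\cap\{|f|>t\})^{1-1/m}.
\]
Put $\N_E(f)=[f]_E$ if $p=1$ and $\N_E(f)=(\int_E|f|^q\ud\|V\|)^{1/q}$ if
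$p>1$.

\begin{citing}[Theorem A, see \ref{thm:decay}]
Suppose the general hypotheses hold.

Then for $\|V\|$ almost all $c$ there is a linear map
$L:\R^n\to\Hom(\R^n,\R^n)$ with
\[
 \lim_{r\to0+}r^{-1-m/q}\,\N_{\B(c,r)}\bigl(\tau-\tau(c)-L(\cdot-c)\bigr)=0.
\]
\end{citing}

For $(m,p)=(2,1)$ this answers Question~4 and the question in Remark~9.4 of
\cite{KM} in the affirmative, see \ref{cor:rates}. The case $p=1$ comes from an
estimate which holds in every ball.

\begin{citing}[Theorem B, see \ref{thm:weak}]
Suppose the general hypotheses hold with $p=1$ and $U=\U(a,2r)$,
$\|V\|(U)\le\Delta r^m$, and $T\in\Gr(n,m)$.

Then, with $\Gamma$ depending only on $m$, $n$, and $\Delta$,
\[
 [\tau-T]_{\B(a,r)}\le\Gamma\Bigl(\|\delta V\|(U)
 +r^{-1}\int_U\|\tau-T\|\ud\|V\|\Bigr).
\]
\end{citing}

The next theorem needs no hypothesis beyond a locally bounded first variation.

\begin{citing}[Theorem C, see \ref{thm:C2}]
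Suppose $1\le m<n$, $V\in\Var_m(U)$, $\|\delta V\|$ is a Radon measure, and
$Z=\{z:\dens^{*m}(\|V\|,z)>0\}$.

Then countably many $m$ dimensional submanifolds of class $2$ cover $\|V\|$
almost all of $Z$. If $U=\R^n$ and $\spt\|V\|$ is compact, then, for $t>0$,
\[
 t\,\|V\|\bigl(Z\cap\{\dens^m(\|V\|,\cdot)\|\ap\mathbf b(V,\cdot)\|>t\}\bigr)^m
 \le\Gamma(m,n)\,\|\delta V\|(\R^n)^{m+1}.
\]
\end{citing}

In particular, Question~2 of \cite{KM} has a positive answer for all powers
below $1/m$, even if $p=1$, and the hypothesis of rectifiability of class $2$
in \cite{San26} is automatically satisfied. Finally, Question~3 is settled for
all finite exponents.

\begin{citing}[Theorem D, see \ref{thm:range}]
Suppose $2\le m<n$, $1\le p\le\infty$, $0<\alpha\le1$, and $1\le\iota<\infty$.

Then the general hypotheses imply
\[
 \limsup_{r\to0+}r^{-\alpha}\Bigl(r^{-m}\int_{\B(c,r)}\|\tau-\tau(c)\|^\iota
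 \ud\|V\|\Bigr)^{1/\iota}<\infty\quad\text{for $\|V\|$ almost all $c$}
\]
if and only if $\alpha\iota\le\min\{2,p^*\}$ and
$(p,\alpha,\iota)\ne(1,1,m/(m-1))$. The answer is the same within the class of
integral varifolds.
\end{citing}

\subsection*{Outline of the proofs}

\subsubsection*{Theorem C}
The unit ball of $\R^n$ is transported to a compact subset of $Z$ by the
gradient of a convex function. This is the transport problem of Brendle and
Eichmair \cite{BE}, which was adapted to varifolds in \cite{Tsi,San26}. Those
papers compute on submanifolds of class $2$. Here the varifold is mollified
instead, and the resulting positive semidefinite matrix field is tested with a
transport map, as in Serre \cite{Ser}. In the limit the Hessian of the convex
function has rank $m$ on at least half of the ball. Hence the conjugate
function has $n-m$ dimensional subdifferentials on a set of positive measure,
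and Alberti's theorem \cite{Alb} on singular sets of convex functions provides
the submanifolds.

\subsubsection*{Theorem B}
Truncating a height function, as in Boccardo and Gallou\"et \cite{BG}, bounds
the quadratic tilt in a horizontal slab. For $m=2$, logarithmically many slabs
matter, so a logarithm is lost. For $n$-Laplace systems the endpoint estimate is
due to Dolzmann, Hungerb\"uhler, and M\"uller \cite{DHM}, but the self-improving
integrability enjoyed by such systems fails for varifolds, see \cite[11.6]{KM}.
The remedy is to truncate the \emph{difference} of the heights of two points
whose projections are close. The resulting inequality, \ref{lem:pairs},
resembles an interaction estimate in the sense of Glimm \cite{Gli}. It requires
no decomposition into sheets. At a suitable scale, most points of large tilt
have many neighbours of small tilt and nearly equal height, and the inequality
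bounds the measure of such pairs.

\subsubsection*{Theorem A}
The case $p>1$ uses level set estimates in the manner of Talenti \cite{Tal} in
place of Theorem~B; compare also \cite{San26}. Theorem~C is then combined with
these estimates by an iteration over scales, an idea of Sch\"atzle \cite{Sch09}
also used in \cite{Men13,KM,San26}. Differentiability follows from a covering
argument of Calder\'on and Zygmund \cite[Theorem~10]{CZ}, adapted to varifolds
in \cite[3.1]{Men09} and \cite[4.2]{KM}.

\subsection*{An open problem}
The exponent $1/m$ in Theorem~C is optimal, see \ref{rem:periodic}, but the
examples showing this have large first variation per unit of mass. Question~2
of \cite{KM}, which assumes bounded mean curvature, is not decided here for
powers between $1/m$ and $1$.

\subsection*{Organisation of the paper}
Section~\ref{sec:notation} fixes the notation and records the basic facts
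needed. Section~\ref{sec:C2} proves Theorem~C. Sections~\ref{sec:weak}
and~\ref{sec:coercive} contain the estimates for $p=1$ and $p>1$.
Section~\ref{sec:decay} derives the decay rates, and Section~\ref{sec:examples}
shows their optimality.

\section{Notation}\label{sec:notation}

The symbols are mostly those of \cite{Fed,All,KM}. Open and closed balls are
$\U(a,r)$ and $\B(a,r)$, and $\vol(m)$ is the volume of the unit ball in
$\R^m$. The mean curvature vector and the second fundamental form are $\mathbf
h$ and $\mathbf b$, and $\|\mathbf b\|=\sup_{|u|=1}|\mathbf b(u,u)|$. For the
varifold called $V$, we abbreviate $\mu=\|V\|$ and $\nu=\|\delta V\|$, and put
$\nabla^Vf=\tau(\nabla f)$. Planes are identified with their orthogonal
projections, and linear maps carry the operator norm. By \cite[8.9\,(3)]{All},
\begin{equation}\label{eq:planes}
 \|S-T\|=\|S\circ T^\perp\|=\|S^\perp\circ T\|\le1
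 \quad\text{for $S,T\in\Gr(n,m)$}.
\end{equation}
If $\eta\ge0$ is smooth, the weighted varifold $\eta V$ satisfies
\begin{equation}\label{eq:weight}
 \delta(\eta V)(\theta)=(\delta V)(\eta\theta)
 -\int S(\nabla\eta)\bullet\theta\ud V(z,S).
\end{equation}

\begin{miniremark}\label{weaknorm}
Suppose $m\ge2$ and $q=m/(m-1)$. Then $E\mapsto[f]_E^q$ is countably
subadditive and $[f+g]_E\le2[f]_E+2[g]_E$. Integrating the distribution
function gives, for $0<\iota<q$ and $t>0$,
\[
 \int_E|f|^\iota\ud\mu\le\frac q{q-\iota}[f]_E^\iota\,\mu(E)^{1-\iota/q},
 \qquad \int_{E\cap\{|f|>t\}}|f|\ud\mu\le m[f]_E^q\,t^{1-q}.
\]
\end{miniremark}

\begin{miniremark}\label{facts}
Suppose $V\in\Var_m(U)$ and $\nu$ is a Radon measure. The following results
will be used.
\begin{enumerate}
\item\label{f:rect} The part of $V$ over $\{z:\dens^{*m}(\mu,z)>0\}$ is
 rectifiable, see \cite[5.5]{All}.
\item\label{f:mono} If $0<\varrho<\ell$ and $\B(z,\ell)\subset U$, then, by the
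 monotonicity identity \cite[\S5]{All},
 \[
  \varrho^{-m}\mu\,\B(z,\varrho)\le\ell^{-m}\mu\,\B(z,\ell)
  +\int_\varrho^\ell t^{-m}\nu\,\B(z,t)\ud t.
 \]
\end{enumerate}
If moreover $\dens^m(\mu,\cdot)\ge1$ almost everywhere, there are positive
numbers $\gamma$ and $\eps_0$, depending only on the dimensions, with the
following properties.
\begin{enumerate}\setcounter{enumi}{2}
\item\label{f:sob} If $m\ge2$ and $0\le f\in\mathscr D(U,\R)$, then
 $\|f\|_{L^{m/(m-1)}(\mu)}\le\gamma(\int|\nabla^Vf|\ud\mu+\int f\ud\nu)$, see
 \cite[\S7]{All} and \cite{MS}.
\item\label{f:low} If $z\in\spt\mu$, $\B(z,s)\subset U$, and
 $\nu\,\B(z,t)\le\eps_0\mu(\B(z,t))^{1-1/m}$ for $0<t<s$, then
 $\mu\,\B(z,s)\ge\eps_0s^m$, see \cite[8.3]{All} and \cite[2.5]{Men09}.
\end{enumerate}
\end{miniremark}

\section{Second order rectifiability}\label{sec:C2}

This section proves Theorem~C. Throughout, $1\le m<n$, $B=\U(0,1)\subset\R^n$,
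and $\mathscr B$ is Lebesgue measure on $B$ normalised to have mass one. The
eigenvalues of a symmetric matrix are $\lambda_1\ge\dots\ge\lambda_n$.

\begin{miniremark}\label{convex}
Three results on convex functions are needed.
\begin{enumerate}
\item\label{c:alex} A convex function $g$ on an open convex set is \emph{twice
 differentiable} at almost every $\xi$. This means that $\nabla g(\xi)$ exists
 and, for a symmetric matrix $\D^2g(\xi)\ge0$, every element of $\partial
 g(\xi+v)$ equals $\nabla g(\xi)+\D^2g(\xi)v+o(|v|)$, uniformly as $v\to0$. The
 distributional Hessian of $g$ is a positive semidefinite measure whose
 absolutely continuous part has density $\D^2g$. See \cite[14.1, 14.25]{Vil}.
\item\label{c:bren} Every compactly supported probability measure on $\R^n$ is
 the image of $\mathscr B$ under the gradient of a convex function on $B$, see
 \cite{Bre,McC}.
\item\label{c:alb} If $f:\R^n\to\R$ is convex, then countably many $m$
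 dimensional submanifolds of class $2$ cover $\HM^m$ almost all of
 $\{z:\dim\partial f(z)\ge n-m\}$, see \cite[Theorem~1]{Alb}.
\end{enumerate}
For a convex Lipschitzian $g:B\to\R$, put $g^*(z)=\sup_{\xi\in B}(\xi\bullet
z-g(\xi))$. This function is convex on $\R^n$ with Lipschitz constant at most
$1$, and $\nabla g(\xi)=z$ implies $\xi\in\partial g^*(z)$.
\end{miniremark}

\begin{lemma}\label{lem:transport}
Suppose $V\in\Var_m(\R^n)$ has compact support, $\alpha=\nu(\R^n)<\infty$, $K$
is compact, $\mu(K)>0$, and $\Lambda=8mn\,\alpha/\mu(K)$.

Then $\Lambda>0$, and there exist a convex Lipschitzian $g:B\to\R$ and a Borel
set $E\subset B$ with $\mathscr B(E)\ge1/2$ such that $\nabla g$ takes all its
values in $K$ and, at each $\xi\in E$, $g$ is twice differentiable with
$\lambda_m(\D^2g(\xi))\ge1/\Lambda$.
\end{lemma}

\begin{proof}
Let $\phi_\eps$, $0<\eps\le1$, be a standard mollifier and define
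\[
 A_\eps(x)=\int\phi_\eps(x-z)S\ud V(z,S),\qquad
 \varrho_\eps(x)=\mu(K)^{-1}\int_K\phi_\eps(x-z)\ud\mu z.
\]
The matrix field $A_\eps$ is smooth, compactly supported, and positive
semidefinite, and $\int|\Div A_\eps|\ud\LM^n\le\alpha$. Choose a convex
$g_\eps:B\to\R$ with $g_\eps(0)=0$ whose gradient carries $\mathscr B$ to
$\varrho_\eps\LM^n$. These functions are uniformly Lipschitzian.

Since $\varrho_\eps\LM^n$ is absolutely continuous, for almost all $\xi$ the
function $g_\eps$ is twice differentiable at $\xi$ and $g_\eps^*$ is twice
differentiable at $x=\nabla g_\eps(\xi)$. Inserting the expansion of $\nabla
g_\eps$ into $\xi+v\in\partial g_\eps^*(\nabla g_\eps(\xi+v))$ then gives
$\D^2g_\eps^*(x)=\D^2g_\eps(\xi)^{-1}$. By the minimax principle, a positive
definite matrix $N$ satisfies $S\bullet N\ge1/\lambda_m(N^{-1})$ for all
$S\in\Gr(n,m)$. Discarding the singular part of the Hessian of $g_\eps^*$, we
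obtain
\[
 \alpha\ge-\int\Div A_\eps\bullet\nabla g_\eps^*\ud\LM^n
 \ge\int A_\eps\bullet\D^2g_\eps^*\ud\LM^n
 \ge\mu(K)\int\frac{\mathrm d\mathscr B}{\lambda_m(\D^2g_\eps)}.
\]
Hence $\alpha>0$, and $\lambda_m(\D^2g_\eps)\ge2n/\Lambda$ outside a set of
$\mathscr B$ measure at most $1/(4m)$. Let $P_\eps$ be zero on that set.
Elsewhere let it be a measurably chosen projection onto the span of $m$
eigenvectors of $\D^2g_\eps$ belonging to $\lambda_1,\dots,\lambda_m$. Then
$\D^2g_\eps\ge(2n/\Lambda)P_\eps$ almost everywhere.

Along a sequence $\eps\to0$, the $g_\eps$ converge uniformly to a convex
function $g$, and $P_\eps\to P$ weakly$^*$ in $L^\infty$. The gradients converge
almost everywhere, so $\nabla g$ carries $\mathscr B$ to a measure supported in
$K$. As $\nabla g$ is continuous on its domain, all its values lie in $K$. The
distributional Hessian of $g_\eps$ dominates $(2n/\Lambda)P_\eps\LM^n$, and this
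passes to the limit. Thus, almost everywhere,
\[
 \D^2g\ge(2n/\Lambda)P,\quad 0\le P\le1,\quad\trace P\le m,
\]
and $\int(m-\trace P)\ud\mathscr B\le1/4$. So $\trace P\ge m-1/2$ on a set of
$\mathscr B$ measure at least $1/2$. There $\lambda_m(P)\ge1/(2n)$, because
$\trace P\le m-1+n\lambda_m(P)$.
\end{proof}

\begin{theorem}\label{thm:C2}
Suppose $U\subset\R^n$ is open, $V\in\Var_m(U)$, $\nu$ is a Radon measure, and
$Z=\{z:\dens^{*m}(\mu,z)>0\}$.

Then the following two statements hold.
\begin{enumerate}
\item\label{C2:cover} Countably many $m$ dimensional submanifolds of class $2$
 cover $\mu$ almost all of $Z$. Hence $\ap\mathbf b(V,z)$ is defined for $\mu$
 almost all $z\in Z$ by requiring it to equal $\mathbf b(M,z)$ almost
 everywhere on $Z\cap M$ for each such submanifold $M$.
\item\label{C2:weak} If $U=\R^n$, $\spt\mu$ is compact, and $t>0$, then
 \[
  t\,\mu\bigl(Z\cap\{\dens^m(\mu,\cdot)\|\ap\mathbf b(V,\cdot)\|>t\}\bigr)^m
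  \le\Gamma\,\nu(\R^n)^{m+1},
 \]
 where $\Gamma$ depends only on $m$ and $n$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \eqref{C2:cover}]
Multiplying $V$ by a cutoff function, see \eqref{eq:weight}, we may assume that
$U=\R^n$ and $\spt\mu$ is compact. By exhaustion, it suffices to show that each
compact $K\subset Z$ with $\mu(K)>0$ meets some submanifold of class $2$ in a
set of positive $\mu$ measure. By \ref{facts}\,\eqref{f:rect} we may assume that
$K$ lies in an $m$ dimensional submanifold $M$ of class $1$, and that
$\mu=\dens^m(\mu,\cdot)\HM^m$ on $K$ with a positive finite density.

Take $\Lambda$, $g$, and $E$ from \ref{lem:transport}. Since $\nabla g$ takes
its values in $M$, for $\xi\in E$ the image of $\D^2g(\xi)$ lies in
$\Tan(M,\nabla g(\xi))$. It therefore equals that plane, and the $m$ dimensional
Jacobian of $\nabla g$ at $\xi$ is at least $\Lambda^{-m}$. As $\nabla g$ is
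pointwise Lipschitzian on $E$, the set $E$ is a countable disjoint union of
Borel sets on which $\nabla g$ is Lipschitzian. With $E_z=E\cap\{\nabla g=z\}$,
the coarea formula \cite[3.2.22]{Fed} gives
\begin{equation}\label{eq:coarea}
 \tfrac12\vol(n)\Lambda^{-m}\le\int_K\HM^{n-m}(E_z)\ud\HM^mz.
\end{equation}
Since $E_z\subset\partial g^*(z)$, we have $\dim\partial g^*(z)\ge n-m$ on a
subset of $K$ of positive $\HM^m$ measure. Now
\ref{convex}\,\eqref{c:alb} applies. The definition of $\ap\mathbf b$ is
consistent, because two submanifolds of class $2$ have the same tangent plane
and second fundamental form at $\HM^m$ almost all points of their intersection.
\end{proof}

\begin{proof}[Proof of \eqref{C2:weak}]
Up to arbitrarily small measure, the set in question is a finite disjoint union
of compact subsets of submanifolds of class $2$. Such a union lies in a single,
possibly disconnected, submanifold. So it suffices to estimate $\mu(K)$ when
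$K$ and $M$ are as above, $M$ is of class $2$, and $\dens^m(\mu,z)\|\mathbf
b(M,z)\|>t$ for $z\in K$.

Suppose $\xi,\xi'\in E_z$. For small $v$ such that $\zeta=\nabla g(\xi+v)$
exists, put $u=\D^2g(\xi)v$. Then $\zeta\in M$ and $\zeta-z=u+o(|v|)$. The
nonzero eigenvalues of $\D^2g(\xi)$ are at least $1/\Lambda$, so monotonicity of
$\nabla g$ yields
\[
 (\zeta-z)\bullet(\xi'-\xi)\le(\zeta-z)\bullet v\le\Lambda|u|^2+o(|v|^2).
\]
The terms of first order show $\xi'-\xi\in\Nor(M,z)$. The left side is then
$\frac12\mathbf b(M,z)(u,u)\bullet(\xi'-\xi)+o(|v|^2)$. Since the roles of $\xi$
and $\xi'$ may be exchanged,
\[
 |\mathbf b(M,z)(u,u)\bullet(\xi'-\xi)|\le2\Lambda|u|^2
 \quad\text{for $u\in\Tan(M,z)$}.
\]
Thus $E_z$ lies in a translate of $\Nor(M,z)$, has diameter at most $2$, and has
width at most $2\Lambda/\|\mathbf b(M,z)\|$ in one normal direction.
Consequently
\[
 \HM^{n-m}(E_z)\le2^{n-m}\Lambda/\|\mathbf b(M,z)\|
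 \le2^{n-m}\Lambda\,\dens^m(\mu,z)/t.
\]
By \eqref{eq:coarea}, $\vol(n)\,t\le2^{n-m+1}\Lambda^{m+1}\mu(K)$. It remains to
insert the value of $\Lambda$.
\end{proof}

\begin{remark}
If $\dens^m(\mu,\cdot)\ge1$ almost everywhere, then \eqref{C2:weak}, applied to
$\eta V$ for cutoff functions $\eta$, shows that $\|\ap\mathbf
b(V,\cdot)\|^\iota$ is locally $\mu$ summable for $0<\iota<1/m$.
\end{remark}

\begin{remark}\label{rem:periodic}
For $m\ge2$, the power $m$ in \eqref{C2:weak} is optimal even for integral
varifolds. Take the product of $\R^{m-2}$ with a nonplanar triply periodic
embedded minimal surface in $\R^3$, and restrict it to a ball of large radius
$R$. For suitable $R$, the total first variation is comparable to $R^m$, while
$\|\mathbf b\|$ exceeds a fixed positive number on a set of measure comparable
to $R^{m+1}$. Rescaling to total first variation $1$ gives varifolds for which
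$\mu\{\|\mathbf b\|>t\}$ is comparable to $t^{-1/m}$, with $t$ arbitrarily
large.
\end{remark}

\section{A weak type estimate for the tilt}\label{sec:weak}

This section proves Theorem~B. Throughout, $2\le m<n$, $q=m/(m-1)$, and
$T\in\Gr(n,m)$. Given a unit vector $e\in T^\perp$, we write $x=T(z)$ and
$y=e\bullet z$, and likewise $x'$ and $y'$ for a second point $z'$.

\begin{lemma}\label{lem:pairs}
Suppose $W\in\Var_m(\R^n)$ has compact support and $\|\delta W\|(\R^n)<\infty$.
Suppose $0\le\phi\in\mathscr D(T,\R)$ is even, $\psi:\R\to[-1,1]$ is smooth,
odd, and nondecreasing, and
\[
 \Phi(z)=\int\phi(x-x')\psi(y-y')\ud\|W\|z'.
\]

Then there holds
\begin{align*}
 &\tfrac12\iint\phi(x-x')\psi'(y-y')\bigl(|S(e)|-|S'(e)|\bigr)^2
  \ud W(z,S)\ud W(z',S')\\
 &\qquad\le(\delta W)(\Phi e)
  +\iint\phi(x-x')\|S-T\|\ud W(z,S)\ud\|\delta W\|z'\\
 &\qquad\quad+\iint|\nabla\phi(x-x')|\,\|S-T\|\,\|S'-T\|^2
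  \ud W(z,S)\ud W(z',S').
\end{align*}
\end{lemma}

\begin{proof}
We omit the arguments $x-x'$ and $y-y'$, and put $a=T(S(e))$ and $a'=T(S'(e))$.
As $\nabla\phi\in T$,
\[
 (\delta W)(\Phi e)=\iint\bigl(\psi\,a\bullet\nabla\phi+\phi\psi'|S(e)|^2\bigr)
 \ud W\ud W.
\]
For fixed $(z,S)$, the vector field $\theta_{z,S}(z')=\phi(x-x')\psi(y-y')a$
satisfies
\[
 (\delta W)(\theta_{z,S})=-\int\bigl(\psi\,S'(a)\bullet\nabla\phi
 +\phi\psi'\,a\bullet a'\bigr)\ud W(z',S').
\]
Integrating this in $(z,S)$ and adding the first equation gives
\begin{multline*}
 \iint\phi\psi'\bigl(|S(e)|^2-a\bullet a'\bigr)\ud W\ud W\\
 =(\delta W)(\Phi e)+\int(\delta W)(\theta_{z,S})\ud W(z,S)
 -\iint\psi\,S'^\perp(a)\bullet S'^\perp(\nabla\phi)\ud W\ud W.
\end{multline*}
By \eqref{eq:planes}, $|a|\le|S(e)|\le\|S-T\|$ and
$|S'^\perp(v)|\le\|S'-T\||v|$ for $v\in T$. This bounds the right side as
claimed. On the left, use $a\bullet a'\le|S(e)||S'(e)|$ and the symmetry of
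$\phi\psi'$ in $z$ and $z'$.
\end{proof}

\begin{lemma}\label{lem:main}
Suppose the general hypotheses hold with $p=1$ and $U=\U(0,8)$,
$\mu(U)\le\Delta$, $\eps>0$, and
\[
 w=\|\tau-T\|,\qquad\alpha=\nu(U)+\int w\ud\mu,\qquad\beta=[w]_U.
\]

Then $[w]_{\U(0,1)}\le\eps\beta+\Gamma\alpha$, where $\Gamma$ depends only on
$m$, $n$, $\Delta$, and $\eps$.
\end{lemma}

\begin{proof}
Notice that $\beta<\infty$, as $w\le1$. We may assume $0<\alpha\le\beta$. The
letter $C$ denotes positive numbers depending only on $m$, $n$, and $\Delta$.

Choose smooth functions $\eta_1$ on $T$ and $\eta_2$ on $T^\perp$ with values in
$[0,1]$, equal to $1$ on $\B(0,2)$, and supported in $\B(0,3)$. Put
$V'=(\eta_2\circ T^\perp)V$ and $W=(\eta_1\circ T)V'$. Then $W$ has compact
support and agrees with $V$ over $\U(0,2)$. Since $|\tau(v)|\le w|v|$ for $v\in
T^\perp$, \eqref{eq:weight} gives
\begin{equation}\label{eq:variations}
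\begin{gathered}
 \|\delta V'\|(U)\le C\alpha,\qquad
 \|\delta W\|\le\bigl(\|\delta V'\|+C\|V'\|\bigr)\llcorner\{|x|\le3\},\\
 |(\delta W)(fe)|\le C\alpha\sup\{|f(z)|:|x|\le3\}
\end{gathered}
\end{equation}
for smooth real valued $f$ and unit vectors $e\in T^\perp$. Fix an even
$\chi\in\mathscr D(T,\R)$ with $0\le\chi\le1$, equal to $1$ on $\B(0,1/2)$, and
supported in $\B(0,1)$. Write $\Cyl(x_0,\ell)=\{z:|x-x_0|\le\ell\}$.

\emph{Step 1: if $x_0\in T$, $|x_0|\le3$, and $\beta^{1/(m-1)}\le\ell\le1$,
then}
\begin{equation}\label{eq:cylinder}
 \|V'\|\,\Cyl(x_0,\ell)\le C\ell^m.
\end{equation}
Let $D<\infty$ be the supremum of $\ell^{-m}\|V'\|\,\Cyl(x_0,\ell)$ over this
range of $\ell$. Put
\[
 I(\ell)=\ell^{-m}\int\chi((x-x_0)/\ell)\ud\|V'\|z,\qquad
 \theta(z)=\chi((x-x_0)/\ell)(x-x_0).
\]
The field $\theta$ is admissible for $V'$, since $\spt\theta\cap\spt\|V'\|$ lies
in $\B(0,5)$. By \eqref{eq:variations} and \ref{weaknorm},
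\begin{align*}
 \ell^{m+1}|I'(\ell)|=\Bigl|\int T\bullet\D\theta\ud\|V'\|\Bigr|
 &\le|(\delta V')(\theta)|+C\int_{\Cyl(x_0,\ell)}w\ud\|V'\|\\
 &\le C\beta\ell(1+D^{1/m}).
\end{align*}
Integrating from $\ell$ to $1$ and using $\beta\ell^{1-m}\le1$ gives
$I(\ell)\le C(1+D^{1/m})$. The cylinder of radius $\ell\le1/2$ has $\|V'\|$
measure at most $(2\ell)^mI(2\ell)$, and every cylinder has measure at most
$\Delta$. Hence $D\le C(1+D^{1/m})$, so $D\le C$.

Now fix a unit vector $e\in T^\perp$, a level $0<s<1$, and numbers $L\ge1$ and
$K\ge1$ with $(2/K)^q\le2^{-m-2}\vol(m)$. Define $\ell$ by
\[
 \ell^{m-1}=K\beta/s.
\]
In Steps 2 and 3 we assume $\ell\le1$, so that \eqref{eq:cylinder} holds for
this $\ell$.

\emph{Step 2: most points have many neighbours of small tilt and nearly equal
height.} Let $\kappa=\min\{1/2,\vol(m)/(8\Delta+8)\}$ and
$\varrho=(\alpha/\kappa)^{1/(m-1)}$. Let $G$ consist of those $z\in\U(0,1)$ for
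which $1\le\dens^m(\mu,z)<\infty$ and
\[
 \nu\,\B(z,t)\le(\kappa/\varrho)\,\mu\,\B(z,t),\qquad
 \int_{\B(z,t)}w\ud\mu\le Ls\,\mu\,\B(z,t)\qquad\text{for $0<t\le1$}.
\]
If the second inequality fails, the integral of $w$ over
$\B(z,t)\cap\{w>Ls/2\}$ exceeds $(Ls/2)\mu\,\B(z,t)$. So the Besicovitch covering
theorem and \ref{weaknorm} give
\begin{equation}\label{eq:bad}
 \mu(\U(0,1)\setminus G)\le C\alpha^q+C\beta^q(Ls)^{-q}.
\end{equation}
Suppose $z\in G$ and put $D_z=\sup_{0<t\le1}t^{-m}\mu\,\B(z,t)<\infty$.
Splitting the integral at $t=\varrho$, we find
\[
 \int_0^1t^{-m}\nu\,\B(z,t)\ud t\le\kappa D_z+\alpha\varrho^{1-m}
 =\kappa(D_z+1).
\]
By \ref{facts}\,\eqref{f:mono}, $D_z\le\Delta+\kappa(D_z+1)$. Hence
$D_z\le2\Delta+1$, and the integral is at most $\vol(m)/4$. Put
\[
 h=8(2\Delta+1)\vol(m)^{-1}Ls\ell.
\]
Let $f(z')$ be a smooth function of $y'$ alone, with values in $[0,1]$ and
$|\nabla f|\le2/h$, such that $f(z)=1$ and $f(z')=0$ for $|y'-y|\ge h$. Then
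$\|\delta(fV)\|\le\nu+(2/h)w\mu$. Applying \ref{facts}\,\eqref{f:mono} to $fV$
between the radii $0$ and $\ell/2$ yields
\[
 \vol(m)\le(\ell/2)^{-m}\int_{\B(z,\ell/2)}f\ud\mu+\vol(m)/4
 +(2/h)Ls(2\Delta+1)\ell,
\]
and the last term equals $\vol(m)/4$. On the other hand,
\[
 \mu\{w>s/2\}\le(2\beta/s)^q=(2/K)^q\ell^m\le2^{-m-2}\vol(m)\ell^m.
\]
Therefore, for $z\in G$,
\begin{equation}\label{eq:neighbours}
 \mu\bigl(\B(z,\ell/2)\cap\{z':|y'-y|\le h,\ w(z')\le s/2\}\bigr)
 \ge2^{-m-2}\vol(m)\ell^m.
\end{equation}

\emph{Step 3: the estimate for pairs.} Apply \ref{lem:pairs} to $W$ with
$\phi=\ell^{-m}\chi(\cdot/\ell)$ and $\psi=\tanh(\cdot/h)$. By
\eqref{eq:neighbours}, its left side is at least
\[
 C^{-1}s^2h^{-1}\mu(G\cap\{|\tau(e)|>s\}).
\]
By \eqref{eq:variations} and \eqref{eq:cylinder}, the first term on its right
side is at most $C\alpha$. So is the second: for the part $\|\delta V'\|$ of
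$\|\delta W\|$ integrate first in $z$, and for the part $C\|V'\|$ integrate
first in $z'$. The third term is at most $C\ell^{-1}\int w^2Pw\ud\|W\|$, where
\[
 Pf(z)=\ell^{-m}\int_{\Cyl(x,\ell)}f\ud\|W\|\quad\text{for $z\in\spt\|W\|$}.
\]
By \eqref{eq:cylinder}, $P1\le C$. By symmetry, $\int Pf\ud\|W\|\le C\int
f\ud\mu$ for $f\ge0$. Moreover, \ref{weaknorm} gives
\[
 Pw\le C\beta\ell^{1-m}\le C/K.
\]
Splitting $w$ at a small multiple of $t$ and using the second inequality of
\ref{weaknorm}, we get $\|W\|\{Pw>t\}\le C(\beta/t)^q$ for $t>0$. Since $w^2\le
w^{q-1/2}$, the first inequality of \ref{weaknorm}, applied to the measure
$\|W\|\le\mu$, now gives
\begin{align*}
 \int w^2Pw\ud\|W\|&\le\int_0^{C/K}\int_{\{Pw>t\}}w^{q-1/2}\ud\|W\|\ud t\\
 &\le C\int_0^{C/K}\beta^{q-1/2}(\beta/t)^{1/2}\ud t\le CK^{-1/2}\beta^q.
\end{align*}
As $h=CLs\ell$, $s^{q-1}\ell=(K\beta)^{q-1}$, and $s<1$, we conclude
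\begin{equation}\label{eq:good}
 s^q\mu(G\cap\{|\tau(e)|>s\})\le CL(K\beta)^{q-1}\alpha+CLK^{-1/2}\beta^q.
\end{equation}

\emph{Step 4: conclusion.} If $\ell>1$, then $s<K\beta$, so
$s^q\mu\{|\tau(e)|>s\}\le s^{q-1}\alpha\le(K\beta)^{q-1}\alpha$. Combining this
with \eqref{eq:bad} and \eqref{eq:good}, and taking the supremum over $s$, we
obtain
\[
 [\tau(e)]_{\U(0,1)}^q\le C\bigl(L^{-q}+LK^{-1/2}\bigr)\beta^q
 +CLK^{q-1}\beta^{q-1}\alpha.
\]
By \eqref{eq:planes}, $w\le\sum_i|\tau(e_i)|$ for an orthonormal basis $(e_i)$
of $T^\perp$. So $w$ satisfies the same estimate. Choose first $L$ and then $K$
large, and apply Young's inequality.
\end{proof}

\begin{theorem}\label{thm:weak}
Suppose the general hypotheses hold with $p=1$ and $U=\U(a,2r)$,
$\mu(U)\le\Delta r^m$, and $w=\|\tau-T\|$.

Then $[w]_{\B(a,r)}\le\Gamma\bigl(\nu(U)+r^{-1}\int w\ud\mu\bigr)$, where
$\Gamma$ depends only on $m$, $n$, and $\Delta$.
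\end{theorem}

\begin{proof}
Assume $a=0$ and $r=1$, and put $\alpha=\nu(U)+\int w\ud\mu$. If $|z|<3/2$ and
$0<8\varrho\le1/2$, then \ref{facts}\,\eqref{f:mono} gives
$\mu\,\B(z,8\varrho)\le2^m\Delta(8\varrho)^m+8\varrho\alpha$. If
$\alpha\le\varrho^{m-1}$, we may apply \ref{lem:main} after rescaling. Otherwise
$[w]_{\U(z,\varrho)}\le\mu(\B(z,8\varrho))^{1/q}\le C\alpha$. In both cases, for
every $\eps>0$,
\[
 [w]_{\U(z,\varrho)}\le\eps[w]_{\U(z,8\varrho)}+C_\eps\alpha/\varrho.
\]
Let $d(z)=3/2-|z|$ and $X=\sup_{|z|<3/2}d(z)[w]_{\U(z,d(z)/4)}<\infty$. The ball
$\U(z,d(z)/4)$ is covered by at most $N=N(n)$ balls $\U(z_i,\varrho)$ centred in
it, with $\varrho=d(z)/48$. Here $d(z_i)\ge3d(z)/4$, so $8\varrho\le d(z_i)/4$.
Hence $X\le N(\frac43\eps X+48C_\eps\alpha)$. Taking $\eps=1/(4N)$ gives $X\le
C\alpha$, and a finite covering of $\B(0,1)$ completes the proof.
\end{proof}

\section{A coercive estimate}\label{sec:coercive}

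This section provides the counterpart of \ref{thm:weak} for $p>1$. The method
is the classical one of \cite{Tal}. The only additional point is that the
argument stops at the level where the mean curvature can no longer be absorbed
in the Sobolev inequality.

\begin{lemma}\label{lem:coercive}
Suppose the general hypotheses hold with $U=\U(0,2)$, $1<p<m$, and $p\le q$.
Suppose $\mu(U)\le\Delta$, $T\in\Gr(n,m)$, and
$f(z)=\|\tau(z)-T\|+|T^\perp(z)|$.

Then
\[
 \Bigl(\int_{\B(0,1)}f^q\ud\mu\Bigr)^{1/q}
 \le\Gamma\Bigl(\int(|\mathbf h(V,\cdot)|+f)^p\ud\mu\Bigr)^{1/p},
\]
where $\Gamma$ depends only on $m$, $n$, $p$, and $\Delta$.
\end{lemma}

\begin{proof}
Write $\|\cdot\|_\iota$ for the norm of $L^\iota(\mu)$, and let $C$ depend only
on $m$, $n$, $p$, and $\Delta$. Put $F=|\mathbf h(V,\cdot)|+f$ and assume
$0<\|F\|_p<\infty$. Take a unit vector $e\in T^\perp$ and $\eta\in\mathscr
D(U,\R)$ equal to $1$ near $\B(0,1)$, and let $u(z)=\eta(z)\,e\bullet z$. It
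suffices to prove $\|u\|_q+\|\nabla^Vu\|_q\le C\|F\|_p$.

Notice $|\tau\bullet\D^2u|\le Cf$. Testing the first variation with $\phi\nabla
u$ thus gives
\begin{equation}\label{eq:poisson}
 \int\nabla^Vu\bullet\nabla^V\phi\ud\mu\le C\int F|\phi|\ud\mu
\end{equation}
for $\phi\in\mathscr D(U,\R)$. Since $\nabla^Vu=0$ almost everywhere on each
level set of $u$, both this inequality and \ref{facts}\,\eqref{f:sob} extend by
approximation to piecewise linear functions of $u$ vanishing at $u=0$.

For integers $k\ge0$ let
\begin{gather*}
 v_k=2^{-k}\Delta,\qquad t_k=\inf\{t\ge0:\mu\{|u|>t\}\le v_k\},\qquad
 d_k=t_{k+1}-t_k,\\
 \phi_k=\min\{(|u|-t_k)^+,d_k\},\qquad a_k=v_k^{1/p-1}\int_0^{v_k}F^*(v)\ud v,
\end{gather*}
where $F^*$ is the decreasing rearrangement of $F$ with respect to $\mu$. Then
$t_0=0$, and Hardy's inequality gives $\sum_ka_k^p\le C\|F\|_p^p$. Let $j$ be
the least $k$ with $v_k^{1/p^*}<4\gamma\|F\|_p$.

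Suppose $k<j$ and $d_k>0$. Then $\mu\{\phi_k>0\}\le v_k$ and
$\mu\{\phi_k=d_k\}\ge v_k/2$. By \ref{facts}\,\eqref{f:sob} and H\"older's
inequality,
\[
 \tfrac12d_kv_k^{1-1/m}\le\gamma v_k^{1/2}\|\nabla^V\phi_k\|_2
 +\gamma d_kv_k^{1-1/p}\|F\|_p.
\]
As $k<j$, the last term is at most half of the left side. From this, and from
\eqref{eq:poisson} with $\phi=\phi_k\operatorname{sign}u$, we get
\[
 d_k\le4\gamma v_k^{1/m-1/2}\|\nabla^V\phi_k\|_2,\qquad
 \|\nabla^V\phi_k\|_2^2\le Cd_kv_k^{1-1/p}a_k.
\]
Hence $\|\nabla^V\phi_k\|_2\le Cv_k^{1/2-1/p^*}a_k$. Since $q\le2$ and $q\le
p^*$, it follows that
\[
 \|\nabla^V\phi_k\|_q\le Ca_k,\qquad\|\phi_k\|_q\le Cv_k^{1/m}a_k.
\]
Almost everywhere on $\{|u|\le t_j\}$, we have $|u|=\sum_{k<j}\phi_k$ and
$|\nabla^Vu|^q=\sum_{k<j}|\nabla^V\phi_k|^q$. As $q\ge p$, summation gives the
required bound on this set. On its complement, $|u|+|\nabla^Vu|\le C$, and the
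measure of the complement is at most $v_j\le C\|F\|_p^q$.
\end{proof}

\section{Decay rates}\label{sec:decay}

The preceding three sections are now combined to prove Theorem~A. Recall that
$\N_E$ is the weak $L^q$ quasinorm on $E$ if $p=1$, and the $L^q$ norm on $E$ if
$p>1$.

\begin{theorem}\label{thm:decay}
Suppose the general hypotheses hold.

Then the following three statements hold as $r\to0+$.
\begin{enumerate}
\item\label{d:O} For $\mu$ almost all $c$,
 $\N_{\B(c,r)}(\tau-\tau(c))=O(r^{1+m/q})$.
\item\label{d:o} If $\sigma:U\to\Hom(\R^n,\R^n)$ is of class $1$, then
 $\N_{\B(c,r)}(\tau-\sigma)=o(r^{1+m/q})$ for $\mu$ almost all $c$ with
 $\tau(c)=\sigma(c)$.
\item\label{d:diff} For $\mu$ almost all $c$ there is a linear map $L$ such that
 \[
  \N_{\B(c,r)}(\tau-\tau(c)-L(\cdot-c))=o(r^{1+m/q}).
 \]
\end{enumerate}
\end{theorem}

\begin{proof}
Replacing $p$ by $\min\{p,2m/(m+1)\}$ changes neither $q$ nor $\N$. So we may
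assume $p<m$ and $p<q$. Let $\psi=\nu$ if $p=1$ and $\psi=|\mathbf
h(V,\cdot)|^p\mu$ if $p>1$. The numbers $C$ below are independent of $r$.

We first prove \eqref{d:O}. By \ref{thm:C2} and differentiation of measures,
$\mu$ almost every $c$ lies on a submanifold $M$ of class $2$ such that
$\tau=\Tan(M,\cdot)$ at $c$ and $\mu$ almost everywhere on $M$, and
\[
 (\mu+\psi)\,\B(c,r)=O(r^m),\qquad\mu(\B(c,r)\setminus M)=o(r^m).
\]
Let $T=\tau(c)$. Put $f_r=\|\tau-T\|$ if $p=1$ and
$f_r=\|\tau-T\|+r^{-1}|T^\perp(\cdot-c)|$ if $p>1$, and define
$X(r)=r^{-m/q}\N_{\U(c,r)}(f_r)$. For small $r$, \ref{thm:weak} and the rescaled
form of \ref{lem:coercive} give
\[
 X(r)\le Cr+C\Bigl(r^{-m}\int_{\U(c,2r)}f_{2r}^p\ud\mu\Bigr)^{1/p}.
\]
Almost everywhere on $M\cap\U(c,2r)$ we have $f_{2r}\le Cr$. Off $M$ we use
\ref{weaknorm} if $p=1$ and H\"older's inequality if $p>1$. This yields
\[
 X(r)\le Cr+C\bigl(r^{-m}\mu(\U(c,2r)\setminus M)\bigr)^{1/p-1/q}X(2r)
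 \le Cr+\tfrac14X(2r)
\]
for small $r$. As $X$ is bounded for small $r$, iteration gives $X(r)=O(r)$.

To prove \eqref{d:o}, we may assume that $\sigma$ is bounded. The set function
$\lambda(E)=\N_E(\tau-\sigma)^q$ is countably subadditive and satisfies
$\lambda\le C\mu$. Let $Z$ be a compact subset of $\{\tau=\sigma\}$. For large
integers $j$, put
\[
 Z_j=Z\cap\{z:\lambda(\U(z,s))\le js^{m+q}\text{ for }0<s\le1/j\}.
\]
These sets are compact, since $\lambda(\U(z,s))=\sup_{t<s}\lambda(\U(z,t))$. By
\eqref{d:O} they cover $\mu$ almost all of $Z$. Moreover, $\mu$ almost all $c\in
Z_j$ satisfy $(\mu+\psi)(\B(c,r)\setminus Z_j)=o(r^m)$. Fix such a point $c$ and
a small $r$.

Suppose $\zeta\in\B(c,r)\cap\spt\mu\setminus Z_j$ and let
$s=\dist(\zeta,Z_j)/2$. Then $\B(\zeta,s)\subset\B(c,2r)\setminus Z_j$, and
$\B(\zeta,s)\subset\U(z,4s)$ for some $z\in Z_j$. By \ref{facts}\,\eqref{f:low}
there are two alternatives. Either $\mu\,\B(\zeta,s)\ge\eps_0s^m$, and then
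$B=\B(\zeta,s)$ satisfies
\[
 \lambda(B)\le j(4s)^{m+q}\le Cr^q\mu(B).
\]
Or some smaller concentric ball $B$ satisfies
\[
 \eps_0\mu(B)^{1-1/m}<\nu(B)\le\psi(B)^{1/p}\mu(B)^{1-1/p},
\]
and then $\lambda(B)\le C\mu(B)\le C\psi(B)^{p^*/p}$. Since $\lambda(Z_j)=0$ and
$p^*/p\ge1$, the Besicovitch covering theorem gives
\[
 \lambda(\B(c,r))\le Cr^q\mu(\B(c,2r)\setminus Z_j)
 +C\psi(\B(c,2r)\setminus Z_j)^{p^*/p}.
\]
This is $o(r^{m+q})$, because $mp^*/p=m+p^*\ge m+q$.

Finally, the tangent plane map of a submanifold of class $2$ locally extends to
a map of class $1$ on $U$. By \ref{thm:C2}, there are countably many such maps
$\sigma$ for which the sets $\{\tau=\sigma\}$ cover $\mu$ almost all of $U$. So
\eqref{d:diff} follows from \eqref{d:o} with $L=\D\sigma(c)$.
\end{proof}

\begin{corollary}\label{cor:rates}
Suppose the general hypotheses hold.

Then, for $\mu$ almost all $c$ and $1\le\iota<\infty$,
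\[
 \int_{\B(c,r)}\|\tau-\tau(c)\|^\iota\ud\mu=
 \begin{cases}
  O(r^{m+\iota})&\text{if $\iota<q$, or $\iota=q$ and $p>1$},\\
  o(r^{m+q}\log(1/r))&\text{if $\iota=q$ and $p=1$},\\
  o(r^{m+q})&\text{if $\iota>q$}.
 \end{cases}
\]
Moreover, if $M$ is an $m$ dimensional submanifold of class $2$, then
\[
 \tau(c)^\perp(\mathbf h(V,c))=\mathbf h(M,c)
 \quad\text{for $\mu$ almost all $c\in U\cap M$}.
\]
\end{corollary}

\begin{proof}
The first case follows from \ref{thm:decay}\,\eqref{d:O}, by \ref{weaknorm} or
H\"older's inequality. For the other two, take a bounded $\sigma$ for which
\ref{thm:decay}\,\eqref{d:o} holds at $c$. Let $f=\|\tau-\sigma\|$, so that
$\|\tau-\tau(c)\|\le f+Cr$ on $\B(c,r)$. Then
\[
 \int_{\B(c,r)}f^\iota\ud\mu\le Cr^{m+\iota}
 +\iota\,\N_{\B(c,r)}(f)^q\int_r^Ct^{\iota-q-1}\ud t,
\]
which gives both cases.

For the last assertion, let $\sigma$ locally extend the tangent plane map of
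$M$, and let $\eta_r$ be a standard cutoff function at scale $r$ about $c$. For
$v\in\R^n$ and $\theta=v-\sigma(v)$,
\[
 (\delta V)(\eta_r\theta)=\int\tau((\tau-\sigma)(v))\bullet\nabla\eta_r\ud\mu
 +\int\eta_r\,\tau\bullet\D\theta\ud\mu.
\]
For almost all $c\in M$, the first integral is $o(r^m)$ by
\ref{thm:decay}\,\eqref{d:o}. Also $\tau(c)\bullet\D\theta(c)=-\mathbf
h(M,c)\bullet v$. Divide by $\int\eta_r\ud\mu$ and let $r\to0+$. At almost all
$c$, the left side tends to $-\mathbf h(V,c)\bullet\tau(c)^\perp(v)$.
\end{proof}

\begin{remark}
For $(m,p)=(2,1)$, \ref{thm:decay}\,\eqref{d:O} answers Question~4 of \cite{KM}.
The second case of \ref{cor:rates} is then \eqref{eq:KM} without integrality,
and the third closes the case left open in \cite[11.5]{KM}.
\end{remark}

\begin{remark}
Theorem~\ref{thm:decay} also holds for $m=p=1$, with $q=\infty$ and $\N_E$ the
essential supremum; for integral varifolds this is contained in
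\cite[Theorem~D]{KM}. Indeed, \cite[12.2]{KM} gives the inequality of
\ref{thm:weak} for the essential supremum under the lower density bound alone,
so the proof of \eqref{d:O} is unchanged. For \eqref{d:o}, define $Z_j$ by
$\N_{\U(z,s)}(\tau-\sigma)\le js$. The second alternative cannot occur for small
$r$, and the first gives $s=o(r)$ uniformly in $\zeta$.
\end{remark}

\section{Examples}\label{sec:examples}

This section shows that the preceding rates, and the hypothesis on the density,
cannot be improved. A \emph{modulus of continuity} is a nondecreasing function
$\omega:[0,1]\to[0,1]$ which is continuous at $0$ and vanishes exactly there.
The first example follows the construction principle of \cite[6.1]{Bra} and
\cite[\S5]{KM}; for related examples see \cite[1.2]{Men09}.

\begin{example}\label{ex:graph}
Suppose $m\ge2$, $1\le p<m$, and $\omega$ is a modulus of continuity.

Then there exist an integral varifold $V$ in $\R^{m+1}$ satisfying the general
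hypotheses, a number $\kappa>0$, and a sequence $r_i\to0+$ such that, for all
$c$ in a set of positive $\mu$ measure,
\[
 t^{m/(m-1)}\mu\bigl(\B(c,2r_i)\cap\{\|\tau-\tau(c)\|>t\}\bigr)
 \ge\kappa\,\omega(r_i)\,r_i^{m+p^*}\quad\text{if $2^mr_i\le t\le1/4$}.
\]
\end{example}

\begin{proof}[Construction]
By \cite[2.5]{KM}, applied to $\omega^{m/(m+p^*)}$, there exist disjoint open
subcubes $Q$ of the unit cube in $\R^m$, a set $A$ of positive measure disjoint
from them, and radii $r_i\to0+$ with the following property. For $a\in A$, each
ball $\U(a,r_i)$ contains one of the cubes with
$\LM^m(Q)\ge\omega(r_i)^{m/(m+p^*)}r_i^m$.

Fix a smooth $\eta:\R\to[0,1]$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on
$[1,\infty)$. If $Q$ has centre $b$ and side length $2R$, put
$\varrho=R^{m/(m-p)}$ and
\[
 k(s)=\tfrac12\min\{s/\varrho,(\varrho/s)^{m-1}\}\,\eta(s/R).
\]
Let $u_Q(x)=-\int_{|x-b|}^\infty k(1-k^2)^{-1/2}\ud s$. This function has a
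Lipschitzian derivative, vanishes outside $Q$, and satisfies $|u_Q|\le R$. At
$|x-b|=s$, its graph has tilt $k(s)$ relative to $T=\R^m\times\{0\}$, and mean
curvature of modulus $|s^{1-m}(s^{m-1}k)'|$. The latter is at most $C/\varrho$
for $s<\varrho$, and at most $C\varrho^{m-1}R^{-m}\le C$ for $\varrho<s<R$. So
the integral of its $p$-th power is at most $CR^m$.

Let $V$ be the varifold of the graph of the Lipschitzian function $\sum_Qu_Q$.
The graphs of the finite partial sums converge to $V$ as varifolds, with mean
curvature bounded in $L^p$. So $V$ satisfies the general hypotheses. Also
$\tau(c)=T$ for almost all $c=(a,0)$ with $a\in A$. If $Q\subset\U(a,r_i)$ is as
above, the graph over $Q$ lies in $\B(c,2r_i)$. Since $(\varrho/R)^{m-1}\le R\le
r_i$, for $2^mr_i\le t\le1/4$ we have $k(s)>t$ whenever $\varrho\le
s<\varrho(2t)^{-1/(m-1)}$. The corresponding annulus has measure at least
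$\frac12\vol(m)\varrho^m(2t)^{-m/(m-1)}$. Finally,
$\varrho^m=R^{m+p^*}\ge2^{-m-p^*}\omega(r_i)r_i^{m+p^*}$.
\end{proof}

\begin{remark}\label{rem:lorentz}
Take $p=1$ and $\omega(r)=1/\log\log(1/r)$ for small $r$. Integrating in $t$
shows that, for every $0<s<\infty$ and large $i$, the Lorentz $L^{q,s}$
quasinorm of $\tau-\tau(c)$ on $\B(c,2r_i)$ is at least a positive multiple of
\[
 r_i^{1+m/q}\,\omega(r_i)^{1/q}(\log(1/r_i))^{1/s}.
\]
So weak $L^q$ cannot be replaced in \ref{thm:decay}\,\eqref{d:O} by any
$L^{q,s}$ with $s<\infty$, and in particular not by $L^q$.
\end{remark}

\begin{theorem}\label{thm:range}
Suppose $2\le m<n$, $1\le p\le\infty$, $0<\alpha\le1$, and $1\le\iota<\infty$.

Then the general hypotheses imply
$\int_{\B(c,r)}\|\tau-\tau(c)\|^\iota\ud\mu=O(r^{m+\alpha\iota})$ for $\mu$
almost all $c$ if and only if $\alpha\iota\le q$ and
$(p,\alpha,\iota)\ne(1,1,m/(m-1))$. In all other cases there is an integral
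counterexample.
\end{theorem}

\begin{proof}
Sufficiency follows from \ref{cor:rates}. For necessity it is enough to consider
$n=m+1$. The exceptional triple is covered by \ref{rem:lorentz}. If
$\alpha\iota>p^*$, use \ref{ex:graph} with $t=1/4$ and $\omega$ as in
\ref{rem:lorentz}. If $\alpha\iota>2$, use \cite[Theorem~C\,(1)]{KM} with the
same $\omega$. It provides an integral varifold satisfying the general
hypotheses for $p=\infty$ such that
\[
 \mu\bigl(\B(c,r)\cap\{\|\tau-\tau(c)\|\ge1/3\}\bigr)
 \ge\omega(r)r^{m+2}(\log(1/r))^{-2}
\]
for arbitrarily small $r$ and all $c$ in a set of positive measure.
\end{proof}

\begin{example}
The lower density bound cannot be omitted from \ref{thm:decay}, even for
stationary rectifiable varifolds. In $\R^{m+1}$, let $V$ be the sum of the plane
$T=\{z_{m+1}=0\}$, with density $1$, and the planes $\{z_1=i2^{-k}\}$, with
weights $k^{-2}2^{-k}$, for all integers $i$ and $k\ge1$. This varifold has
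locally finite mass and is stationary and rectifiable. For $c\in T$ and small
$r$, choose $k$ with $2^{-k}\le r/2<2^{1-k}$. One of the planes of generation
$k$ meets $\B(c,r/2)$, so
\[
 \mu\bigl(\B(c,r)\cap\{\|\tau-T\|=1\}\bigr)\ge\kappa\,r^{m+1}(\log(1/r))^{-2}
\]
with $\kappa=\kappa(m)>0$. Since $\tau(c)=T$ for almost all $c\in T$, the
conclusion of \ref{thm:decay}\,\eqref{d:O} fails for every exponent $q>1$.
\end{example}

\end{document}
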